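\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{restate}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Mean, Median and Maximal Rates of Escape Agree,\\ via Gap Amplification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the median, the mean and the $L^2$ norm of the displacement of simple random walk on a finitely generated group have the same order, settling a problem recorded by Hutchcroft. The same is true of every quantile, every $L^p$ norm and the maximal displacement. Specifically, we show that the walk lies within distance $r$ of its starting point at time $n$ with probability $O((r+1)/L)$, where $L$ is the expected maximal displacement up to time $n$. The proof is a gap amplification: a ball that catches the walk with probability $\eta$ can be dilated by a factor $O(1/\eta)$ so that it holds the entire trajectory with probability $0.99$. The constants depend neither on the group nor on the number of generators, and this allows us to deduce the corresponding statements for entropy.
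\end{abstract}

\section{Introduction}

The rate of escape measures how far a random walk has travelled after $n$ steps. Let $G=(V,E)$ be a connected, locally finite, vertex-transitive simple graph of degree $d\ge2$, for example a Cayley graph of a finitely generated group. Let $\rho$ be the graph distance, let $X_0=o,X_1,X_2,\dots$ be simple random walk, and write
\[
R_n=\rho(o,X_n),\qquad R_n^*=\max_{k\le n}R_k .
\]
There are several natural ways to summarize these random variables by one number.

\begin{defin}\label{def:rates}
For $0<q<1$, the \emph{$q$-quantile rate of escape} is
\[
m_q(n)=\min\{r:\P(R_n\le r)\ge q\},
\]
and $m_{1/2}(n)$ is the \emph{median} rate. For $1\le p<\infty$, the \emph{$L^p$ rate} is $\norm{R_n}_p=(\E R_n^p)^{1/p}$ and the \emph{maximal $L^p$ rate} is $\norm{R_n^*}_p$. The $L^1$ rate is called the \emph{mean} rate.
\end{defin}

Different techniques control different rates. Embeddings into Hilbert space lead to $L^2$ estimates, entropy is naturally compared with the mean, and estimates on exit times concern the maximum. When the walk has positive speed, all of the rates are linear. On infinite groups of polynomial growth all of them have order $\sqrt n$ \cite{HSC93}. Between these cases there is a wide range of behavior. The mean rate on $\mathbb Z\wr\mathbb Z$ has order $n^{3/4}$ (see \cite{Ers03}), and Brieussel and Zheng \cite{BZ21} realize every sufficiently regular function between $\sqrt n$ and $n$. Hutchcroft \cite[Section 1.1]{Hut24} records the following problem as open; see \cite{Zhe22} for background.

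\begin{problem}\label{prob:main}
Do the mean, median and $L^2$ rates of escape have the same order on every finitely generated group?
\end{problem}

A positive answer must exclude a walk that usually stays close to its starting point but sometimes ends up much farther away. This calls for a \emph{small-ball estimate}, meaning an upper bound on $\P(R_n\le r)$. Lee and Peres \cite{LP13} proved that $\E R_n=\Omega(\sqrt n)$ on infinite transitive graphs, and Lee, Peres and Smart \cite{LPS16} strengthened this to
\begin{equation}\label{eq:lps}
\P(R_n\le r)=O(r/\sqrt n)\qquad(r\ge1).
\end{equation}
For groups of superpolynomial growth with a regular spectral profile, Hutchcroft \cite{Hut24} replaced the right side by any power of $r/\sqrt n$. Bounds of this form say nothing once $r\ge\sqrt n$, and that is the range that matters for a superdiffusive walk.

Our first result is a small-ball estimate at the walk's own scale, whatever that scale may be. It holds on every \emph{unimodular} transitive graph. This class, defined in Section~\ref{sec:prelim}, contains all Cayley graphs and all finite or amenable transitive graphs.

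\begin{thm}\label{thm:smallball}
On every unimodular transitive graph, for all $n\ge0$ and $r\ge0$,
\[
\P(R_n\le r)\le\frac{6(4r+1)}{1+\E R_n^*}.
\]
\end{thm}

The walk on $\mathbb Z$ shows that the linear dependence on $r$ is optimal. Together with the theorem of Lee and Peres, this estimate recovers \eqref{eq:lps}, and it is stronger than \eqref{eq:lps} whenever the walk is superdiffusive. Its proof also answers Problem~\ref{prob:main}.

\begin{thm}\label{thm:rates}
On every unimodular transitive graph, for all $n\ge0$, $0<q<1$ and $1\le p<\infty$,
\[
(1-q)\,m_q(n)\le\E R_n\le\norm{R_n}_p\le\norm{R_n^*}_p\le\frac{39p}{q}\,\bigl(8m_q(n)+1\bigr).
\]
On every infinite transitive graph, any two of the rates in Definition~\ref{def:rates} are within a constant factor of each other for all large $n$.
\end{thm}

For example, the walk is called diffusive in \cite{Hut24} if $\liminf_n\P(R_n\le C\sqrt n)>0$ for some $C$. By Theorem~\ref{thm:rates}, this weak condition already forces $\E[(R_n^*)^2]=O(n)$.

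The proofs work for any invariant metric in which the steps have length at most one. By adapting the metric to the walk we obtain a similar result for entropy. Let $P$ be the transition matrix, and put $I_n=-\log P^n(o,X_n)$, so that $H_n=\E I_n$ is the entropy of $X_n$. Logarithms are natural.

\begin{thm}\label{thm:entropy}
On every unimodular transitive graph, for all $n\ge1$ and $s\ge0$,
\[
\P(I_n\le s)\le\frac{90s}{H_n}.
\]
Consequently, for $0<q<1$, the smallest set $A$ with $\P(X_n\in A)\ge q$ satisfies
\[
\tfrac q2\,e^{qH_n/180}\le|A|\le e^{H_n/(1-q)}.
\]
\end{thm}

When $H_n$ grows linearly, the Shannon theorem for groups \cite{Der80,KV83} gives $I_n/H_n\to1$. Theorem~\ref{thm:entropy} applies also when the entropy is sublinear, and it holds uniformly over finite graphs.

Our method resembles the gap amplification for small-set expansion of Raghavendra and Schramm \cite{RS14}, which builds on work of Arora, Barak and Steurer \cite{ABS10}. They consider a set that retains more than an $\eta$ fraction of its mass after $t$ steps of a lazy walk. From it they produce a set, at most $4/\eta$ times larger, whose expansion is $O(\sqrt{\log(1/\eta)/t})$. The key step is to read the retained mass as a squared norm at time $t/2$, so that a hypothesis about one time constrains the walk at many times. We cannot apply their theorem directly, because it starts the walk from a random point of the set. In a regular tree of degree at least three, a walk from the center of a large ball stays there for a long time, although every finite set expands well. Our proof has a similar step, with the inner product replaced by the probability that two random points are close. This form need not be positive semidefinite, but we show that it obeys a Cauchy--Schwarz inequality if the radius is doubled. The loss of $1/\eta$ then appears in the radius of the set instead of its volume.

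The other ingredients are classical in spirit. We use a coarse version of the relation between the range of a walk and its Green function \cite{DE51}, and the tail iteration of Hoffmann-J{\o}rgensen \cite{HJ74}. Comparisons between the probabilities that two independent points are close, at different radii, were studied on the real line by Alon and Yuster \cite{AY95}.

\section{Preliminaries}\label{sec:prelim}

Let a group $\Gamma$ act transitively on a countable set $V$, and fix $o\in V$. A function $F$ on $V\times V$ is \emph{invariant} if $F(\gamma x,\gamma y)=F(x,y)$ for all $\gamma\in\Gamma$. We call the action \emph{unimodular} if every invariant $F\ge0$ satisfies the mass-transport identity
\begin{equation}\label{eq:mtp}
\sum_xF(o,x)=\sum_xF(x,o).
\end{equation}
A transitive graph is unimodular if some transitive group of automorphisms has this property. A group acting on itself satisfies \eqref{eq:mtp}, because $F(o,x)=F(x^{-1},o)$ when $o$ is the identity. For finite $V$, both sides equal $|V|^{-1}\sum_{x,y}F(x,y)$. Soardi and Woess \cite{SW90} proved that amenable transitive graphs are unimodular; see also \cite[Chapter 8]{LP16}.

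\paragraph{Symmetric walks.} It will be useful to choose the metric separately from the walk.

\begin{defin}
A \emph{symmetric walk} consists of a transitive unimodular action on $V$, an invariant stochastic matrix $P$ with $P(x,y)=P(y,x)$, and an invariant metric $\rho$ on $V$. It has \emph{unit steps} if $\rho(x,y)\le1$ whenever $P(x,y)>0$.
\end{defin}

We keep the notation $X_n,R_n,R_n^*$ in this setting. We write $B(x,r)$ for the closed ball and $p_n=P^n(o,\cdot)$ for the law of $X_n$. The \emph{small-ball profile} of the walk is
\[
a_n(r)=\P(R_n\le r).
\]
By transitivity and the strong Markov property, the walk \emph{restarts} at every stopping time $\tau$. That is, given $\tau<\infty$ and the past, the array of distances $(\rho(X_{\tau+i},X_{\tau+j}))_{i,j\ge0}$ has the same law as $(\rho(X_i,X_j))_{i,j\ge0}$.

\paragraph{The collision form.} For probability measures $\alpha,\beta$ on $V$, let
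\[
K_r(\alpha,\beta)=\sum_{x,y}\alpha(x)\beta(y)\,\one[\rho(x,y)\le r].
\]
For $r=0$ this is the usual inner product, and the following fact is the identity $\langle P^jv,P^kv\rangle=\langle v,P^{j+k}v\rangle$ for the point mass $v$ at $o$.

\begin{fact}\label{fact:collision}
For all $j,k\ge0$ and $r\ge0$, we have $K_r(p_j,p_k)=a_{j+k}(r)$.
\end{fact}
\begin{proof}
The function
\[
F(x,z)=P^j(x,z)\sum_yP^k(z,y)\,\one[\rho(x,y)\le r]
\]
is invariant. The Markov property gives $\sum_zF(o,z)=a_{j+k}(r)$. Since $P^j(x,o)=p_j(x)$, we also have $\sum_xF(x,o)=K_r(p_j,p_k)$. Now apply \eqref{eq:mtp}.
\end{proof}

\paragraph{Nets and packings.} Given $s\ge0$, we build a net along the trajectory. Let $\tau_1=0$ and
\[
\tau_{i+1}=\inf\{k>\tau_i:\ \rho(X_k,X_{\tau_j})>s\text{ for all }j\le i\},
\]
where $\inf\emptyset=\infty$. These are stopping times, and we call the points $X_{\tau_i}$ the \emph{centers}. Let $N_n(s)$ be the number of $i$ with $\tau_i\le n$.

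For an interval $J$ of times, let $\Pi(J,s)$ be the largest size of a subset of $\{X_k:k\in J\}$ whose pairwise distances all exceed $s$. We abbreviate $\Pi([0,n],s)$ to $\Pi_n(s)$.

\begin{fact}\label{fact:net}
For all $s\ge0$ and $n\ge0$:
\begin{enumerate}
\item[(a)] Each $X_k$ is within distance $s$ of a center $X_{\tau_i}$ with $\tau_i\le k$.
\item[(b)] $\Pi_n(2s)\le N_n(s)\le\Pi_n(s)$.
\item[(c)] If the first $n$ steps have length at most $\Delta$, then $R_n^*+\Delta\le(s+\Delta)N_n(s)$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (a) is immediate from the definition of the $\tau_i$. Two points at distance more than $2s$ cannot be within $s$ of the same center, and the centers are pairwise more than $s$ apart. This proves (b).

For (c), apply (a) at time $\tau_{i+1}-1$. If $\tau_{i+1}\le n$, this shows that $X_{\tau_{i+1}}$ is within $s+\Delta$ of an earlier center. By induction, $R_{\tau_i}\le(i-1)(s+\Delta)$ whenever $\tau_i\le n$. Using (a) once more, we get $R_n^*\le(N_n(s)-1)(s+\Delta)+s$.
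\end{proof}

\begin{fact}\label{fact:submult}
For all integers $i,j\ge1$,
\[
\P(\Pi_n(s)\ge i+j)\le\P(\Pi_n(s)\ge i)\cdot\P(\Pi_n(s)\ge j).
\]
\end{fact}
\begin{proof}
Let $\sigma$ be the first time $k$ with $\Pi_k(s)\ge i$. The points visited before time $\sigma$ contribute at most $i-1$ points to any packing. So if $\Pi_n(s)\ge i+j$, then $\sigma\le n$ and $\Pi([\sigma,\sigma+n],s)\ge j$. Restarting the walk at $\sigma$ gives the claim.
\end{proof}

\paragraph{Organization.} Section~\ref{sec:profile} relates the small-ball profile to the size of the net. Section~\ref{sec:amp} derives the amplification statement and Theorems~\ref{thm:smallball} and~\ref{thm:rates}, and Section~\ref{sec:entropy} proves Theorem~\ref{thm:entropy}. Appendix~\ref{app:levy} compares the upper tails of $R_n$ and $R_n^*$. Appendix~\ref{app:variance} treats steps of unbounded length, and Appendix~\ref{app:discussion} discusses the hypotheses.

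\section{Small-ball profile of symmetric walks}\label{sec:profile}

The results of this section need no bound on the lengths of the steps.

\begin{theorem}\label{thm:profile}
For every symmetric walk and all $n\ge0$ and $r\ge0$,
\[
\frac{a_n(r)}{6}\le\frac1{\E N_n(4r)}\le\frac1{n+1}\sum_{k=0}^na_k(4r).
\]
\end{theorem}

The right inequality is Lemma~\ref{lem:upper} with $s=4r$, and the left inequality is Lemma~\ref{lem:lower}. The applications use only the left one; the right one shows how little it loses.

\begin{lemma}\label{lem:upper}
For all $s\ge0$, we have $n+1\le\E N_n(s)\cdot\sum_{k=0}^na_k(s)$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:net}(a), each of the times $0,\dots,n$ is counted at least once in the sum
\[
\sum_{i\ge1}\one[\tau_i\le n]\sum_{k=0}^n\one[\rho(X_{\tau_i},X_{\tau_i+k})\le s].
\]
Take expectations, restarting the walk at each $\tau_i$.
\end{proof}

\begin{lemma}\label{lem:lower}
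For all $r\ge0$, we have $a_n(r)\cdot\E N_n(4r)\le6$.
\end{lemma}

The idea is as follows. Suppose the walk has a good chance of being near its starting point at time $n$. Cutting the path at an intermediate time, we see that two independent walks have a good chance of ending near each other. The Cauchy--Schwarz inequality turns this into a statement about two walks of equal length. Since the cut can be made anywhere, the walk must spend a good fraction of its time near its starting point. It then does the same near every center of the net, and there is only enough time for a few centers.

\begin{proof}
Fix $0\le j\le n$. By Fact~\ref{fact:collision}, Lemma~\ref{lem:cs} below, and Fact~\ref{fact:collision} again,
\begin{align*}
a_n(r)=K_r(p_j,p_{n-j})
&\le K_{2r}(p_j,p_j)+K_{2r}(p_{n-j},p_{n-j})\\
&=a_{2j}(2r)+a_{2(n-j)}(2r).
\end{align*}
Put $g=\sum_{j=0}^na_{2j}(2r)$. Summing over $j$ gives
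\begin{equation}\label{eq:manytimes}
(n+1)\,a_n(r)\le2g.
\end{equation}

Now build the net with $s=4r$. For each $i$ with $\tau_i\le n$, define the set of times
\[
T_i=\{\tau_i+2j:\ 0\le j\le n,\ X_{\tau_i+2j}\in B(X_{\tau_i},2r)\}.
\]
Set $T_i=\emptyset$ if $\tau_i>n$. The centers are more than $4r$ apart, so the balls $B(X_{\tau_i},2r)$ are disjoint. Hence the $T_i$ are disjoint subsets of $\{0,\dots,3n\}$. Restarting the walk at $\tau_i$ shows that $\E|T_i|=g\cdot\P(\tau_i\le n)$. Therefore
\begin{equation}\label{eq:budget}
g\cdot\E N_n(4r)=\sum_i\E|T_i|\le3n+1.
\end{equation}
Combining \eqref{eq:manytimes} and \eqref{eq:budget}, we obtain
\[
a_n(r)\cdot\E N_n(4r)\le\frac{2(3n+1)}{n+1}\le6.\qedhere
\]
\end{proof}

It remains to prove the substitute for the inequality $2\langle\alpha,\beta\rangle\le\norm\alpha_2^2+\norm\beta_2^2$. It uses no symmetry, and no assumption on the growth of balls.

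\begin{lemma}\label{lem:cs}
Let $\alpha,\beta$ be probability measures on a countable metric space. For every $r\ge0$,
\[
K_r(\alpha,\beta)\le K_{2r}(\alpha,\alpha)+K_{2r}(\beta,\beta).
\]
\end{lemma}
\begin{proof}
Let $u(x)=\beta(B(x,r))$ and $w(y)=\alpha(B(y,r))$, and define
\begin{align*}
U&=\{x:\ u(x)\le w(y)\text{ for some }y\in B(x,r)\},\\
W&=\{y:\ w(y)\le u(x)\text{ for some }x\in B(y,r)\}.
\end{align*}
If $\rho(x,y)\le r$, then comparing $u(x)$ with $w(y)$ shows that $x\in U$ or $y\in W$. Thus
\[
K_r(\alpha,\beta)\le\sum_{x\in U}\alpha(x)u(x)+\sum_{y\in W}\beta(y)w(y).
\]
Let $x\in U$, and let $y$ be as in the definition of $U$. Since $B(y,r)\subseteq B(x,2r)$,
\[
u(x)\le\alpha(B(y,r))\le\alpha(B(x,2r)).
\]
So the first sum is at most $\sum_x\alpha(x)\,\alpha(B(x,2r))=K_{2r}(\alpha,\alpha)$. Exchanging the roles of $\alpha$ and $\beta$ bounds the second sum by $K_{2r}(\beta,\beta)$.
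\end{proof}

\section{Gap Amplification}\label{sec:amp}

We first prove Theorem~\ref{thm:smallball}, in the generality needed later.

\begin{restate}[Restatement of Theorem~\ref{thm:smallball}]
Every symmetric walk with unit steps satisfies
\[
a_n(r)\le\frac{6(4r+1)}{1+\E R_n^*}.
\]
\end{restate}
\begin{proof}
Fact~\ref{fact:net}(c) with $\Delta=1$ gives $1+\E R_n^*\le(4r+1)\,\E N_n(4r)$. Apply Lemma~\ref{lem:lower}.
\end{proof}

The next proposition turns weak information about the endpoint into strong information about the whole path.

\begin{prop}\label{prop:amp}
Suppose that a symmetric walk satisfies $a_n(r)\ge\eta>0$, and let $\Pi=\Pi_n(8r)$. Then for all integers $j\ge1$ and all $1\le p<\infty$,
\[
\E\Pi\le\frac6\eta,\qquad
\P\Bigl(\Pi\ge\frac{13j}{\eta}\Bigr)\le2^{-j},\qquad
\norm{\Pi}_p\le\frac{39p}{\eta}.
\]
If the walk has unit steps, then $R_n^*\le(8r+1)\Pi$. In that case, with probability at least $1-2^{-j}$, all of $X_0,\dots,X_n$ lie in the ball of radius $13j(8r+1)/\eta$ around $o$.
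\end{prop}
\begin{proof}
By Fact~\ref{fact:net}(b) and Lemma~\ref{lem:lower}, we have $\E\Pi\le\E N_n(4r)\le6/\eta$. Let $\ell=\lceil12/\eta\rceil$, so that $\ell\le13/\eta$. Markov's inequality gives $\P(\Pi\ge\ell)\le1/2$, and then Fact~\ref{fact:submult} gives $\P(\Pi\ge j\ell)\le2^{-j}$. This proves the tail bound.

It follows that $\P(\eta\Pi/13>\lambda)\le2^{1-\lambda}$ for every real $\lambda\ge0$. Since $\int_0^\infty p\lambda^{p-1}e^{-\lambda}\,d\lambda\le p^p$ for $p\ge1$,
\[
\E(\eta\Pi/13)^p\le\int_0^\infty p\lambda^{p-1}2^{1-\lambda}\,d\lambda\le\frac{2p^p}{(\log2)^p}\le(3p)^p.
\]
Finally, for unit steps, Fact~\ref{fact:net}(b,c) gives $R_n^*\le(8r+1)N_n(8r)\le(8r+1)\Pi$.
\end{proof}

\begin{restate}[Restatement of Theorem~\ref{thm:rates}]
Simple random walk on a unimodular transitive graph satisfies
\[
(1-q)\,m_q(n)\le\E R_n\le\norm{R_n}_p\le\norm{R_n^*}_p\le\frac{39p}{q}\,\bigl(8m_q(n)+1\bigr).
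\]
On every infinite transitive graph, any two of the rates in Definition~\ref{def:rates} are within a constant factor of each other for all large $n$.
\end{restate}
\begin{proof}
We treat the two kinds of graph separately.

\paragraph{Unimodular graphs.} By the definition of $m_q(n)$, we have $\P(R_n\ge m_q(n))\ge1-q$. This gives the first inequality. The next two are immediate. The last is Proposition~\ref{prop:amp} with $r=m_q(n)$ and $\eta=q$.

If the graph is infinite, the walk almost surely leaves every finite set, so $\E R_n^*\to\infty$. The last inequality then shows that $m_q(n)\to\infty$, so the additive $1$ can be absorbed for large $n$. Thus every rate is within a constant factor of $\E R_n$, and the factor depends only on $p$ or $q$.

\paragraph{Other transitive graphs.} A transitive graph that is not unimodular is nonamenable \cite{SW90}. Hence there is $\theta<1$ such that $P^n(o,x)\le\theta^n$ for all $x$ and $n$ \cite[Chapter 6]{LP16}. For small enough $c>0$,
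\[
\P(R_n\le cn)\le d^{\,cn+1}\theta^n\longrightarrow0.
\]
Since $R_n^*\le n$, all of the rates have order $n$.
\end{proof}

\section{Entropy}\label{sec:entropy}

To study the walk on a set other than a ball, we add edges to the graph until the set is contained in a ball of radius one. The new degree may be enormous, but Theorem~\ref{thm:smallball} does not depend on it.

\begin{restate}[Restatement of Theorem~\ref{thm:entropy}]
For simple random walk on a unimodular transitive graph and $n\ge1$, we have $\P(I_n\le s)\le90s/H_n$ for all $s\ge0$. The smallest set $A$ with $\P(X_n\in A)\ge q$ satisfies $\frac q2e^{qH_n/180}\le|A|\le e^{H_n/(1-q)}$.
\end{restate}
\begin{proof}
Every entry of $P^n$ is at most $1/d$, so $I_n\ge\log d$. We may therefore assume that $s\ge\log d\ge\log2$.

Form a graph $G'$ from $G$ by joining all distinct $x,y$ with $P^n(x,y)\ge e^{-s}$. This relation is symmetric and invariant, and the degree of $G'$ is at most $d+e^s\le2e^s$. Let $\rho'$ be the distance in $G'$, and put $R'=\rho'(o,X_n)$. The \emph{original} matrix $P$, together with $\rho'$, is a symmetric walk with unit steps. The event $I_n\le s$ implies $R'\le1$. So Theorem~\ref{thm:smallball}, in the form proved in Section~\ref{sec:amp} and with $r=1$, gives
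\begin{equation}\label{eq:newmetric}
\P(I_n\le s)\cdot(1+\E R')\le30.
\end{equation}

At most $(2e^s)^k$ vertices $x$ satisfy $\rho'(o,x)=k$. Give each such vertex the weight
\[
w(x)=2^{-k-1}(2e^s)^{-k}.
\]
Then $\sum_xw(x)\le1$, and $-\log w(x)\le(k+1)(s+2\log2)\le3s(k+1)$. By Jensen's inequality,
\[
H_n\le\E[-\log w(X_n)]\le3s\,(1+\E R').
\]
Combining this with \eqref{eq:newmetric} proves the first assertion.

Now let $A$ be a finite set with $\P(X_n\in A)\ge q$, and take $s=\log(2|A|/q)$. Then
\[
q\le\P(I_n\le s)+|A|e^{-s}\le\frac{90s}{H_n}+\frac q2.
\]
Thus $s\ge qH_n/180$, which is the lower bound on $|A|$. For the upper bound, consider the set $\{x:p_n(x)\ge e^{-H_n/(1-q)}\}$. It has at most $e^{H_n/(1-q)}$ elements, and by Markov's inequality it contains $X_n$ with probability at least $q$.
\end{proof}

\appendix

\section{Equivalence of Two Upper Tails}\label{app:levy}

When a ball holds more than two thirds of the mass, an easier argument compares $R_n^*$ with $R_n$. It does not reach the median, but it remains accurate far into the tail. The result is an analogue of the maximal inequalities of L\'evy and of Montgomery-Smith \cite{MS93} for sums in Banach spaces. The last step of the proof is Ottaviani's stopping argument.

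\begin{prop}
Every symmetric walk with unit steps satisfies, for all $n\ge0$ and $r\ge0$,
\[
\P(R_n^*>3r+1)\le3\,\P(R_n>r).
\]
\end{prop}
\begin{proof}
Let $\delta=\P(R_n>r)$. We may assume that $\delta<1/3$. Fix $j\le n$. Conditioning on $X_{n-j}$ shows that, from some starting point, a $j$-step walk ends in $B(o,r)$ with probability at least $1-\delta$. By transitivity, some ball of radius $r$ has $p_j$-measure at least $1-\delta$. Fact~\ref{fact:collision} then gives
\[
a_{2j}(2r)=K_{2r}(p_j,p_j)\ge(1-\delta)^2\ge1-2\delta>1/3.
\]
Allowing one extra step for parity, we get $a_k(2r+1)\ge1/3$ for all $k\le n$.

Let $\sigma$ be the first time with $R_\sigma>3r+1$. If $\sigma\le n$ and $\rho(X_\sigma,X_n)\le2r+1$, then $R_n>r$. Restarting the walk at $\sigma$ gives $\delta\ge\frac13\P(\sigma\le n)$.
\end{proof}

\section{From Bounded Steps to Finite Variance}\label{app:variance}

Let $\Gamma$ be an infinite finitely generated group with a word metric $\rho$. Let $\mu$ be a symmetric probability measure whose support generates $\Gamma$, and let $X_n$ be the product of $n$ independent samples from $\mu$. This is a symmetric walk. Write $\xi_k=\rho(X_{k-1},X_k)$.

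\begin{theorem}
Suppose that $\norm{\xi_1}_p<\infty$ for some $2\le p<\infty$, and let $0<q<1$. Then $m_q(n)$, $\E R_n$ and $\norm{R_n^*}_p$ are within a constant factor of each other for all large $n$.
\end{theorem}
\begin{proof}
As before, $(1-q)m_q(n)\le\E R_n\le\norm{R_n^*}_p$. Put $r=m_q(n)$, $\Pi=\Pi_n(8r)$ and $\Delta=\max_{k\le n}\xi_k$. Fact~\ref{fact:net}(b,c) gives
\begin{equation}\label{eq:longsteps}
R_n^*\le\Pi\cdot(8r+\Delta).
\end{equation}
For each $1\le k\le n$,
\[
\Pi\le\Pi([0,k-1],8r)+\Pi([k,n],8r).
\]
Both terms on the right are at most $\Pi$. They depend only on the increments other than the $k$th, so their sum is independent of $\xi_k$. Hence
\[
\E(\Pi\Delta)^p\le\sum_{k=1}^n\E[\xi_k^p\,\Pi^p]\le n\norm{\xi_1}_p^p\,(2\norm{\Pi}_p)^p.
\]
By \eqref{eq:longsteps} and Proposition~\ref{prop:amp},
\[
\norm{R_n^*}_p\le\frac{39p}{q}\bigl(8r+2n^{1/p}\norm{\xi_1}_p\bigr).
\]
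Since $p\ge2$, it remains to show that $r=\Omega(\sqrt n)$.

We use the following result, proved in \cite[Theorem 2.2]{LPSZ20} and attributed there to Erschler: for such a walk, the expected exit time from $B(o,t)$ is $O(t^2)$ for $t\ge1$. It gives $c>0$ such that $\P(R_n^*\le c\sqrt n)\le1/4$ for large $n$. Proposition~\ref{prop:amp} gives $\P(\Pi>24/q)\le1/4$. With $\delta=cq/48$, the finite second moment gives
\[
\P(\Delta>\delta\sqrt n)\le n\,\P(\xi_1>\delta\sqrt n)\longrightarrow0.
\]
So for large $n$ there is an outcome on which none of these three events occurs. On that outcome, \eqref{eq:longsteps} yields $c\sqrt n\le(24/q)(8r+\delta\sqrt n)$. Therefore $r\ge cq\sqrt n/384$.
\end{proof}

\section{Discussion of the Hypotheses}\label{app:discussion}

Transitivity cannot be dropped. Join $\mathbb Z^3$ to a $3$-regular tree by one edge. Both parts are transient, so the walk has a positive probability of eventually staying in either one. The low quantiles of $R_n$ then have order $\sqrt n$, while the mean has order $n$.

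Without symmetry of the steps, no universal constant is possible. Let $n$ be a positive multiple of $4$, and consider the free product $\langle t\mid t^n\rangle*\langle a\rangle$ with its standard word metric. Let each step be $a$ with probability $1/(4n)$ and $t$ otherwise. Then $X_n$ is the identity with probability at least $3/4$, so the median of $R_n$ is $0$. For each $j$, the probability that step $j$ is the only step equal to $a$ is at least $3/(16n)$. If $n/4\le j-1\le3n/4$, this event implies $R_n\ge n/4$. Hence $\E R_n\ge3n/128$.

Finally, our results compare different summaries of one walk. They do not compare the walks defined by two different generating sets of a group, which is the stability problem also discussed in \cite{Hut24}. They do show that the answer to that problem is the same for every rate in Definition~\ref{def:rates}.

\end{document}
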